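\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
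\newcommand{\sE}{\mathsf{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}

\begin{document}

\title[Local cohomology of matrix invariants]{Infinitely Many Associated Primes in the Local Cohomology of Matrix Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A central problem on local cohomology, posed by Huneke, is to decide when a local cohomology module has only finitely many associated primes. For the ring of invariants of a representation of a reductive group, finiteness always holds in characteristic zero, and a conjecture of Raedschelders, \v{S}penko and Van den Bergh predicts that it persists in large characteristic. In this paper, we show that it fails in every positive characteristic, already for the invariants of two matrices under simultaneous conjugation. The size of the matrices does not depend on the characteristic. The infinitely many primes come from a class in the second cohomology of $GL_2$, which isolates the Frobenius pullback of a normal bundle inside a local cohomology module.
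\end{abstract}

\maketitle

\section{Introduction}

Local cohomology was introduced by Grothendieck in the early 1960s. The modules $H^i_I(R)$ are rarely finitely generated, and in 1990 Huneke asked whether they at least have finitely many associated primes \cite[Problem 4]{Hun}. Huneke and Sharp proved this for regular rings of positive characteristic \cite{HuS}, Lyubeznik for regular local and affine algebras of characteristic zero \cite{Lyu}, and Bhatt, Blickle, Lyubeznik, Singh and Zhang for smooth $\mathbb{Z}$-algebras \cite{BBLSZ}. The first counterexamples were hypersurfaces, found by Singh over $\mathbb{Z}$ \cite{Sin} and by Katzman over a field \cite{Kat}. Singh and Swanson then gave $F$-regular ones \cite{SS}. More recently, Ma found counterexamples among ramified regular local rings \cite{Ma}, and Bhatt and Ma found local cohomology modules with infinitely many minimal primes \cite{BM}. The problem is now to determine which natural classes of rings have the finiteness property.

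\subsection{Local cohomology of invariant rings}

Let a reductive group $G$ act linearly on a polynomial ring $S$. In characteristic zero, $S^G$ is a direct summand of $S$, and so it inherits the finiteness property, as N\'u\~nez-Betancourt showed \cite{NB}. This argument is unavailable in characteristic $p$, where even the classical invariant rings seldom split off from $S$ \cite{HJPS}.

The expected replacement for the splitting has been \emph{finite $F$-representation type} (FFRT), the condition that the modules $R^{1/p^e}$ are all direct sums of copies of finitely many finitely generated modules. Smith and Van den Bergh introduced this condition and proved it for invariants of linearly reductive groups \cite{SV}. It implies the finiteness of associated primes, by work of Takagi and Takahashi \cite{TT}, Hochster and N\'u\~nez-Betancourt \cite{HN}, and Dao and Quy \cite{DQ}. Raedschelders, \v{S}penko and Van den Bergh established FFRT for the Pl\"ucker ring of $Gr(2,n)$ when $p\geq\max\{n-2,3\}$. They conjectured it for the general reductions modulo $p$ of every ring of reductive invariants \cite[Conjecture 1.3]{RSV}. In the other direction, Hashimoto and Singh found a group of order $9$, acting in characteristic $3$, whose invariant ring does not have FFRT \cite{HaS}. That ring is not $F$-pure, and their result does not concern associated primes. To our knowledge, no ring of invariants of a representation of a reductive group was known to have a local cohomology module with infinitely many associated primes.

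\subsection{Statement of the main theorem}

Let $K$ be an algebraically closed field, and let
\[
R_{n,m}=K[M_n^{m}]^{GL_n}
\]
be the ring of invariants of $m$ matrices of size $n$ under simultaneous conjugation. By the usual measures, this ring behaves equally well in all characteristics. It is obtained by base change from a ring over $\mathbb{Z}$ \cite{Don}, it is factorial, and it is strongly $F$-regular in positive characteristic \cite{Has}. Here is an informal version of our main result, Theorem \ref{T:Main}.

\begin{theorem}
For all but finitely many pairs $(n,m)$ with $n\geq 22$ and $m\geq 2$, the ring $R_{n,m}$ has a local cohomology module with infinitely many associated primes if and only if $K$ has positive characteristic.
\end{theorem}

The proof has two parts. First, we show that equivariant local cohomology on the representation space of any quiver reappears in the local cohomology of $R_{n,m}$, once the space of matrices is large enough. This step adapts the \'etale local description by quivers of Le Bruyn and Procesi \cite{LP}. It also compares group cohomology with local cohomology, in the manner of Ellingsrud and Skjelbred \cite{ES} and Kemper \cite{Kem}.

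Second, we compute one such module for an explicit quiver. As in work of Van den Bergh \cite{VdB} and Teleman \cite{Tel}, we filter by the order of the pole along a smooth subvariety. The connecting maps in this filtration are hard to control. The new point is that in characteristic $p$ there is a cohomological degree in which only one layer contributes, and that layer contributes only through the Frobenius pullback of the normal bundle. The resulting module has an explicit presentation. We find its associated primes by means of tridiagonal matrices, following the method of Katzman \cite{Kat} and of Singh and Swanson \cite{SS}.

\subsection{Directions for future work}

We have not tried to optimize the constants, and it would be interesting to know the least $n$ for which finiteness fails. Our construction relies on continuous families of quiver representations, and it does not decide the question for generic determinantal rings or for Pl\"ucker rings. We also do not know whether the support of $H^i_I(R_{n,m})$ is always closed.

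\subsection{Organization of the paper}

Section \ref{S:Background} reviews good filtrations and equivariant cohomology with supports, and gives the precise form of the main theorem. Section \ref{S:Quivers} deduces the theorem from three propositions, whose proofs are deferred. Two of them concern divided powers and are proved in Section \ref{S:Divided}. The third produces the associated primes and is proved in Section \ref{S:Tridiagonal}.

\section{Local cohomology of matrix invariants}\label{S:Background}

From now on, $K$ is algebraically closed of characteristic $p>0$. For a vector space or vector bundle $W$, we write $S^jW$ for the symmetric power and $D^jW=(S^jW^*)^*$ for the divided power. These are naturally isomorphic when $j<p$.

\subsection{Good filtrations and associated primes}

We call a rational $GL_n$-module \textbf{good} if it has an exhaustive ascending filtration by dual Weyl modules. The symmetric powers of the standard module and of its dual are good, as are all powers of the determinant. We use the following standard results.

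\begin{theorem}\label{T:Standard}
Let $GL_n$ act on $X=M_n^m$ by conjugation.
\begin{enumerate}
\item[(a)] Good modules have no higher cohomology. Direct sums, direct summands and tensor products of good modules are good \textup{(\cite[II.4]{Jan}, \cite{Mat})}.
\item[(b)] The module $K[X]$ is good \textup{(\cite{Don})}.
\item[(c)] The algebra $R_{n,m}$ is finitely generated, and $(M\otimes K[X])^{GL_n}$ is a finitely generated module over it for every finite-dimensional module $M$. The map $X\to\Spec R_{n,m}$ is surjective and sends closed stable sets to closed sets \textup{(\cite{Ses})}.
\item[(d)] The fiber of this map through an irreducible tuple is a single orbit \textup{(\cite{Art})}.
\end{enumerate}
\end{theorem}

The next lemma lets us detect associated primes over a polynomial ring of our choice.

\begin{lemma}\label{L:Ass}
\textup{(a)} If $B\to B'$ is a homomorphism of Noetherian rings and $M$ is a $B'$-module, then $\Ass_BM$ consists of the contractions of the primes in $\Ass_{B'}M$.

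\textup{(b)} Let $M$ be a module over $K[t_1,\dots,t_s,\tilde t_1,\dots,\tilde t_s]$ on which each $t_j-\tilde t_j$ is locally nilpotent. Then $\Ass_{K[t]}M$ and $\Ass_{K[\tilde t\,]}M$ are in bijection.
\end{lemma}

\begin{proof}
The contraction of an associated prime is clearly associated. Conversely, suppose that the annihilator of $x\in M$ in $B$ is a prime $\fp$. Take an irredundant primary decomposition of the annihilator of $x$ in $B'$. Then $\fp$ is the contraction of one component, and hence of its radical. This proves (a). Part (b) follows, because every associated prime over $K[t,\tilde t\,]$ contains all the $t_j-\tilde t_j$.
\end{proof}

\subsection{Equivariant cohomology with supports}

Let a linear algebraic group $G$ act on a variety $X$. For a stable locally closed subset $\Lambda$ and an equivariant quasi-coherent sheaf $\mathcal F$, put
\[
H^i_\Lambda(X/G,\mathcal F)=H^i\bigl(G,R\Gamma_\Lambda(X,\mathcal F)\bigr).
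\]
This is cohomology with supports on the quotient stack. We omit $\mathcal F$ when it is $\cO_X$. We recall the usual formal properties.

\begin{enumerate}
\item[(E1)] The groups are unchanged on replacing $X$ by a stable open neighborhood of $\Lambda$, on inducing from $G$ to a larger group, or on multiplying $G$ by a general linear group that acts trivially.
\item[(E2)] They commute with direct limits in $\mathcal F$. They form long exact sequences in $\mathcal F$, and also for a closed stable subset of $\Lambda$ and its complement. They are modules over $\Gamma(X,\cO_X)^G$, and an invariant that vanishes on $\Lambda$ acts locally nilpotently. If $X$ is smooth, then $H^i_\Lambda(X/G)=0$ for $i<\operatorname{codim}\Lambda$.
\item[(E3)] If an equivariant \'etale map $X'\to X$ carries a closed stable subvariety $\Lambda'$ isomorphically onto a closed subvariety $\Lambda$, then $H^i_\Lambda(X/G)\cong H^i_{\Lambda'}(X'/G)$. Indeed, $\Lambda'$ is open and closed in the preimage of $\Lambda$, and so \'etale excision applies.
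\item[(E4)] Let $\Xi$ be a smooth closed stable subvariety of a smooth $X$, with normal bundle $N$ of rank $r$. The local cohomology sheaves $\cH^i_\Xi(\cO_X)$ vanish for $i\neq r$. The annihilators of the powers of the ideal of $\Xi$ form an exhaustive filtration of $\cH^r_\Xi(\cO_X)$, with quotients $\det N\otimes D^jN$ for $j\geq0$.
\end{enumerate}

For the origin in a representation $W$, the filtration in (E4) is split by the grading. The local cohomology module is then
\[
\delta(W)=\bigoplus_{j\geq0}\det W\otimes D^jW .
\]
If $z=(z_1,\dots,z_r)$ are coordinates on $W$, we also denote it by $\delta(z)$. It has a basis of monomials in which every $z_i$ has negative exponent. We use the K\"unneth formula for $R\Gamma_\Lambda$ freely.

\subsection{The failure of finiteness}

We can now state the main result precisely.

\begin{theorem}\label{T:Main}
Let $K$ be an algebraically closed field of positive characteristic. Suppose that either
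\[
n\geq22\ \text{ and }\ m\geq562,\qquad\text{or}\qquad n\geq2136\ \text{ and }\ m\geq2 .
\]
Then there is an ideal $I\subset R_{n,m}$ such that $H^j_I(R_{n,m})$ has infinitely many associated primes. One can take $j=768$ in the first case and $j=2134$ in the second.
\end{theorem}

\begin{corollary}
For these $n$ and $m$, the ring $R=R_{n,m}$ has the following properties.
\begin{enumerate}
\item[(a)] It is not a direct summand of any regular ring.
\item[(b)] Some localization $R_f$ has infinite length over the ring of differential operators of $R$.
\item[(c)] It does not have FFRT. In particular, \cite[Conjecture 1.3]{RSV} fails for $R_{n,m}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from \cite{HuS} and Lemma \ref{L:Ass}(a), and part (c) from \cite{HN,DQ}. For (b) we use the argument of \cite{Lyu}. If $\fp$ is a maximal associated prime of a simple $D$-module, then its $\fp$-power torsion is a nonzero $D$-submodule, so $\fp$ is its only associated prime. If every $R_f$ had finite length, then so would $H^j_I(R)$, by the \v{C}ech complex, and it would have finitely many associated primes.
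\end{proof}

\section{From quivers to matrices}\label{S:Quivers}

For a quiver $Q$ with a nonzero vector space $E_v$ of dimension $e_v$ at each vertex, the group $GL(E)=\prod_vGL(E_v)$ acts on the representation space $\Rep(Q,E)$. A loop at a vertex of dimension one gives an invariant coordinate on this space.

\begin{definition}
A \textbf{witness of degree $i$} consists of a pair $(Q,E)$, a list $t=(t_1,\dots,t_s)$ of loops at vertices of dimension one, and a stable locally closed subset $\Lambda\subset\Rep(Q,E)$, such that
\[
H^i_\Lambda\bigl(\Rep(Q,E)/GL(E)\bigr)
\]
has infinitely many associated primes over $K[t]$. The witness is \textbf{closed} if $\Lambda$ is closed.
\end{definition}

We have two tasks: to pass from a witness to the ring $R_{n,m}$, and to construct a witness.

\subsection{Lifting a witness to a space of matrices}

\begin{lemma}\label{L:Close}
Adding one loop at a vertex of dimension one, which may be a new vertex, turns a witness of degree $i$ into a closed witness of degree $i+1$.
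\end{lemma}

\begin{proof}
Let $y$ be the new coordinate, and let $\partial=\overline\Lambda\setminus\Lambda$. The set
$\Sigma=(\overline\Lambda\times\{0\})\cup(\partial\times\bA^1)$
is closed, and the complement of $\partial\times\bA^1$ in it is $\Lambda\times\{0\}$. The resulting exact sequence
\[
H^{i+1}_\partial\otimes K[y]\longrightarrow H^{i+1}_\Sigma\longrightarrow H^i_\Lambda\otimes\delta(y)\longrightarrow H^{i+2}_\partial\otimes K[y]
\]
is $K[t]$-linear and graded by the degree in $y$. Its part of degree $-1$ identifies $H^i_\Lambda$ with a direct summand of $H^{i+1}_\Sigma$.
\end{proof}

\begin{proposition}\label{P:Transfer}
Let $(Q,E,t,\Sigma)$ be a closed witness of degree $i$, with at most $m-1$ arrows for each ordered pair of vertices. Put $j=i+\sum_ve_v^2$. If
\[
n\geq\sum_ve_v\qquad\text{and}\qquad(m-1)(n-1)>j,
\]
then $H^j_I(R_{n,m})$ has infinitely many associated primes for some ideal $I$.
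\end{proposition}

\begin{proof}
Write $R=R_{n,m}$ and $K^n=\bigoplus_vE_v\oplus E_*$, where $E_*$ may be zero. Let $\bG=GL_n$ and $\bL=GL(E)\times GL(E_*)$, and let $\fl$ be the space of block diagonal matrices. Denote the matrices in $X=M_n^m$ by $X_0,\dots,X_{m-1}$. Placing the arrows of $Q$ in distinct blocks of $X_1,\dots,X_{m-1}$ gives a decomposition of $\bL$-modules
\[
M_n^{m-1}=\Rep(Q,E)\oplus X'.
\]

\emph{Step 1: the support.} Choose distinct scalars $\kappa_v$. Let $\chi_v(z)\in R[z]$ be the quotient when $\det(z-X_0)$ is divided, with remainder, by $(z-\kappa_v)^{e_v}$. Put $\Delta=\prod_v\chi_v(\kappa_v)\in R$. In the open set $X_\Delta$, let $X^\flat$ be the reduced closed subvariety on which $\dim\ker(X_0-\kappa_v)\geq e_v$ for all $v$. At a point of $X^\flat$, the eigenvalue $\kappa_v$ has algebraic and geometric multiplicity exactly $e_v$, and its spectral projector is
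\[
\pi_v=\chi_v(X_0)/\chi_v(\kappa_v).
\]
These projectors define an equivariant morphism $X^\flat\to\bG/\bL$. Hence
\begin{equation}\label{E:Flat}
X^\flat\cong\bG\times^{\bL}\bigl(\mathfrak d\times M_n^{m-1}\bigr),
\end{equation}
where $\mathfrak d\subset\fl$ consists of the matrices that equal $\kappa_v$ on each $E_v$ and have no $\kappa_v$ as an eigenvalue on $E_*$. Let $\widehat\Sigma\subset X_\Delta$ be the closed subset corresponding to $\mathfrak d\times\Sigma\times X'$.

\emph{Step 2: its equivariant cohomology.} Let $\fl^\circ\subset\fl$ be the open set where $\Delta\neq0$ and no two blocks share an eigenvalue. It contains $\mathfrak d$ as a closed subset. For $X_0\in\fl^\circ$, the commutator with $X_0$ is invertible on $M_n/\fl$. So the action map
$\bG\times^{\bL}(\fl^\circ\times M_n^{m-1})\to X_\Delta$
is \'etale. By \eqref{E:Flat}, (E3) and (E1),
\begin{equation}\label{E:Slice}
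H^j_{\widehat\Sigma}(X_\Delta/\bG)\cong
H^i\Bigl(\bL,\ R\Gamma_\Sigma\bigl(\Rep(Q,E),\cO\bigr)\otimes\delta\Bigl(\bigoplus_v\End E_v\Bigr)\otimes K[\mathfrak d]\otimes K[X']\Bigr).
\end{equation}
Each of the last three factors has the trivial $\bL$-module as a direct summand. For the first it is the summand with $D^0$, and for the other two it is split off by evaluation at an $\bL$-fixed point. Therefore $H^i_\Sigma(\Rep(Q,E)/GL(E))$ is a $K[t]$-linear direct summand of \eqref{E:Slice}.

Suppose that the loop $t_a$ is at the vertex $v$ and has been placed in $X_l$. Then $\tilde t_a=\tr(\pi_vX_l)\in R_\Delta$ agrees with $t_a$ on $\mathfrak d\times\Sigma\times X'$. So $t_a-\tilde t_a$ is locally nilpotent on \eqref{E:Slice}. By Lemma \ref{L:Ass}, the module $H^j_{\widehat\Sigma}(X_\Delta/\bG)$ has infinitely many associated primes over $K[\tilde t\,]$, and hence over $R_\Delta$.

\emph{Step 3: descent to the invariant ring.} The image of $\widehat\Sigma$ in $\Spec R_\Delta$ is closed. Let $J\subset R_\Delta$ be its ideal, and let $\Sigma'\subset X_\Delta$ be its preimage. By Theorem \ref{T:Standard}(d), every tuple in $\Sigma'\setminus\widehat\Sigma$ is reducible. The tuples preserving some subspace of dimension $r$, where $0<r<n$, form a set of codimension at least
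\[
mr(n-r)-r(n-r)\geq(m-1)(n-1)>j .
\]
So (E2) gives $H^j_{\widehat\Sigma}(X_\Delta/\bG)\cong H^j_{\Sigma'}(X_\Delta/\bG)$.

Compute $R\Gamma_{\Sigma'}(X_\Delta,\cO)$ by the \v{C}ech complex on generators of $J$. Its terms are sums of localizations of $K[X]$ at invariants, and each such localization is a direct limit of copies of the good module $K[X]$. The terms thus have no higher $\bG$-cohomology, and
\[
H^j_{\Sigma'}(X_\Delta/\bG)\cong H^j_J(R_\Delta)=H^j_I(R)_\Delta,\qquad\text{where } I=J\cap R .
\]
Since this localization has infinitely many associated primes, so does $H^j_I(R)$.
\end{proof}

\subsection{Construction of a witness}\label{S:Construction}

Let $V=K^2$ and $G=GL(V)$. Put
\[
(d_0,d_1,d_2,d_3)=(0,2,4,2),\qquad V_v=V^{\oplus d_v},\qquad E_v=K\oplus V_v .
\]
Let $Y$ be the representation space of the quiver with these four spaces and the arrows
\[
\alpha_1,\alpha_2\colon1\to2,\qquad\alpha_3,\alpha_4\colon3\to2,\qquad
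\beta_{v1},\beta_{v2}\colon v\to0,\qquad\gamma_v\colon0\to v\qquad(v=1,2,3).
\]
We write the linear map attached to an arrow $\eta\colon v\to v'$ in block form as
\[
\begin{pmatrix}b_\eta&\nu_\eta\\ c_\eta&a_\eta\end{pmatrix},\qquad
b_\eta\in K,\quad\nu_\eta\in V_v^*,\quad c_\eta\in V_{v'},\quad a_\eta\in\Hom(V_v,V_{v'}).
\]
The entries $b_\eta$ of $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ are called $x_1,x_2,u_1,u_2$, and that of $\beta_{vl}$ is called $w_{vl}$.

Each $a_{\alpha_l}$ is a $4\times2$ array of endomorphisms of $V$. Call these endomorphisms $a_1,\dots,a_{32}$, and put
\[
A=K[\End(V)^{32}],\qquad B=A^G .
\]
Let $\varphi=(\varphi_1,\dots,\varphi_s)$, with $s=560$, be the list of the invariants $\tr a_i$, $\det a_i$, and $\tr(a_ia_j)$ for $i<j$. Their common zeros are tuples of proportional nilpotent matrices, on which all invariants of positive degree vanish. By Theorem \ref{T:Standard}(c) and the graded Nakayama lemma, $B$ is finite over $K[\varphi]$.

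Let $\Pi$ be the group of tuples
\[
\left(\begin{pmatrix}z_v&f_v\\0&g^{\oplus d_v}\end{pmatrix}\right)_{v=0,1,2,3},\qquad z_v\in K^*,\quad f_v\in V_v^*,\quad g\in G .
\]
Thus $\Pi=U\rtimes(T\times G)$, with $U=\bigoplus_vV_v^*$ and $T=(K^*)^4$. Let $Y^+\subset Y$ be the subspace where all $\nu_\eta$ vanish. Let $\Omega\subset Y^+$ be the open set where $b_{\gamma_v}\neq0$ and $(w_{v1},w_{v2})\neq(0,0)$ for $v=1,2,3$. It is stable under $T\times G$.

\begin{lemma}\label{L:Immersion}
The action map $U\times\Omega\to Y$ is an isomorphism onto a smooth, locally closed, $\Pi$-stable subvariety $\Xi$ of codimension $32$. Along $\Omega$, the normal bundle $N$ of $\Xi$ is the cokernel of the subbundle inclusion
\begin{equation}\label{E:Gamma}
\Gamma\colon(V^*)^{\oplus8}\otimes\cO\longrightarrow(V^*)^{\oplus24}\otimes\cO,\qquad
f\longmapsto\bigl(f_2a_{\alpha_l}-x_lf_1,\ \ f_2a_{\alpha_{l+2}}-u_lf_3,\ \ -w_{vl}f_v\bigr),
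\end{equation}
where $l=1,2$ and $v=1,2,3$.
\end{lemma}

\begin{proof}
For $f\in U$ and $y\in Y^+$, the arrow $\beta_{vl}$ of $f\cdot y$ is the row $(w_{vl},\,-w_{vl}f_v)$. Choose an index $l(v)$ for each $v$, and restrict to the open sets where all $w_{v,l(v)}$ are nonzero. There we can read off $f$ from these rows, apply $f^{-1}$, and project to $Y^+$. This gives a left inverse of the action map $U\times Y^+\to Y$, which is therefore a closed immersion over the union of these open sets. So $U\times\Omega\to Y$ is a locally closed immersion. To first order in $f$, the entry $\nu_\eta$ of $f\cdot y$ is $f_{v'}a_\eta-b_\eta f_v$, which gives \eqref{E:Gamma}.
\end{proof}

Let $\Pi$ act trivially on $\bA^s$, with coordinates $t$. Our support is the $\Pi$-stable closed subset
\[
\Lambda=\{(f\cdot y,\,t)\ :\ f\in U,\ y\in\Omega,\ u_1(y)=u_2(y)=0,\ t=\varphi(y)\}\ \subset\ \Xi\times\bA^s .
\]
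Our coefficients are the $\Pi$-module
\[
M=D^pW\otimes(\det W)^{\otimes16},\qquad\text{where } W=\Hom(E_0,V).
\]

Three propositions describe the resulting cohomology. We state them here and prove them in the next two sections. Let $V^{*(1)}\subset S^pV^*$ be the span of the $p$-th powers, and define
\[
\Theta=H^2\bigl(G,\ D^pV\otimes V^{*(1)}\otimes A\bigr).
\]

\begin{proposition}\label{P:Theta}
If $P$ is a good $G$-module, then $H^i(G,D^pV\otimes P)=0$ for $i\geq2$, and $H^i(G,D^pV\otimes V^{*(1)}\otimes P)=0$ for $i\geq3$. Moreover, $H^2(G,D^pV\otimes V^{*(1)})=K$, and $\Theta$ is a finitely generated $B$-module.
\end{proposition}

Each $a_i$ acts $A$-linearly and $G$-equivariantly on $V^*\otimes A$. Raising its entries to the $p$-th power gives an endomorphism of $V^{*(1)}\otimes A$, and hence a $B$-linear operator $\theta(a_i)$ on $\Theta$. Write $\theta(a_{\alpha_l})$ for the corresponding $4\times2$ array of operators. With new variables $t'=(t'_1,\dots,t'_s)$, put
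\[
\sE=K[x]\otimes\delta(u)\otimes\delta(w)\otimes\delta(t'),
\]
and let $t_j$ act on $\Theta\otimes\sE$ as $\varphi_j+t'_j$.

\begin{proposition}\label{P:Cokernel}
The $K[t]$-module $H^{s+39}_\Lambda\bigl((Y\times\bA^s)/\Pi,\ M\otimes\cO\bigr)$ is the cokernel of the map $(\Theta\otimes\sE)^{8}\to(\Theta\otimes\sE)^{24}$ given by
\begin{equation}\label{E:GammaP}
f\longmapsto\bigl(f_2\theta(a_{\alpha_l})-x_l^pf_1,\ \ f_2\theta(a_{\alpha_{l+2}})-u_l^pf_3,\ \ -w_{vl}^pf_v\bigr),\qquad f_v\in(\Theta\otimes\sE)^{d_v}.
\end{equation}
\end{proposition}

\begin{proposition}\label{P:Primes}
The cokernel of \eqref{E:GammaP} has infinitely many associated primes over $K[t]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:Main}]
Enlarge the quiver by a vertex $4$ with $E_4=V$. Add $d_v$ arrows $v\to4$ for $v=1,2,3$, sixteen arrows $0\to4$, and $s$ loops $t$ at the vertex $0$. The five spaces have dimensions $1,5,9,5,2$.

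For $v=1,2,3$, the arrows $v\to4$ form a map $E_v\to V_v$. The triples of surjective maps form an open orbit of $GL(E)$, and the stabilizer of the standard projections is $\Pi$. So the corresponding open subset of the representation space is
\[
GL(E)\times^{\Pi}\bigl(Y\times\bA^s\times W^{16}\bigr).
\]
Take the support induced from $\Lambda\times\{0\}$. The origin of $W^{16}$ has codimension $32$, and $M$ is a direct summand of $\delta(W)^{\otimes16}$. Hence the cohomology with this support in degree $s+71=631$ has the module of Proposition \ref{P:Cokernel} as a direct summand. By Proposition \ref{P:Primes}, we have a witness of degree $631$.

For the first case of the theorem, apply Lemma \ref{L:Close} at the vertex $0$. The resulting closed witness has degree $632$ and at most $561$ parallel arrows. It has $\sum e_v=22$ and $\sum e_v^2=136$. Proposition \ref{P:Transfer} applies, with $j=768$, whenever $n\geq22$ and $m\geq562$.

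For the second case we remove the parallel arrows. Move each loop $t_a$ to its own new vertex of dimension one. Replace every other arrow $\eta\colon v\to v'$ by a path $v\to v_\eta\to v'$ through a new vertex with $E_{v_\eta}=E_v$, and restrict to the open set where the arrows $v\to v_\eta$ are invertible. By (E1), the cohomology is unchanged. Then apply Lemma \ref{L:Close} at another new vertex. Among the vertices $v_\eta$, twelve have dimension $5$, six have dimension $9$, and nineteen have dimension $1$. Thus
\[
\sum e_v=22+561+133=716,\qquad\sum e_v^2=136+561+805=1502 .
\]
Proposition \ref{P:Transfer} applies, with $j=632+1502=2134$, whenever $n\geq2136$ and $m\geq2$.
\end{proof}

\section{Divided powers and the Frobenius twist}\label{S:Divided}

\subsection{A class in the second cohomology of $GL_2$}

Let $L=D^{p-2}V\otimes\det V$. Since $p-2<p$, the modules $L$ and $L^*$ are simple and good. There are exact sequences of $G$-modules
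\begin{align}
0\longrightarrow D^pV\longrightarrow D^{p-1}V\otimes V\longrightarrow L\longrightarrow0,\label{E:Seq1}\\
0\longrightarrow V^{*(1)}\longrightarrow S^pV^*\longrightarrow L^*\longrightarrow0.\label{E:Seq2}
\end{align}
The first is dual to a Koszul complex. In the second, the quotient has the character of the simple module $L^*$, and so is isomorphic to it. In both, the middle term is good.

Neither sequence splits. For \eqref{E:Seq2}, this holds because a dual Weyl module has simple socle. If \eqref{E:Seq1} split, then $D^pV$ would be good, and so isomorphic to $S^pV$ by its character. Now $V^{(1)}$ is a submodule of $S^pV$, is a quotient of $D^pV$, and occurs only once as a composition factor. It would therefore be a proper direct summand of $S^pV$, which is impossible.

\begin{proof}[Proof of Proposition \ref{P:Theta}]
Tensoring \eqref{E:Seq1} with $P$ gives the first vanishing statement. The three-term complex
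\[
\bigl(D^{p-1}V\otimes V\to L\bigr)\otimes\bigl(S^pV^*\to L^*\bigr)\otimes P
\]
is a resolution of $D^pV\otimes V^{*(1)}\otimes P$ by good modules, so its invariants compute the cohomology. This gives the second vanishing statement. It also presents $H^2$ as a quotient of $(L\otimes L^*\otimes P)^G$, so $\Theta$ is finitely generated by Theorem \ref{T:Standard}(c).

For $P=K$, the group $H^2$ is the quotient of $(L\otimes L^*)^G=K$ by the images of
\[
\Hom_G(L,D^{p-1}V\otimes V)\qquad\text{and}\qquad\Hom_G(L^*,S^pV^*).
\]
Both images are zero, since the two sequences do not split.
\end{proof}

\subsection{The Frobenius pullback of the normal bundle}

Let $F$ denote the absolute Frobenius morphism. For any vector bundle $N$ there is a natural exact sequence, familiar from the cohomology of polynomial functors \cite{FS}:
\begin{equation}\label{E:FourTerm}
0\longrightarrow F^*N\longrightarrow S^pN\longrightarrow D^pN\longrightarrow F^*N\longrightarrow0 .
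\end{equation}
In a local basis, the middle map sends a monomial $e^\mu$ to $\mu!\,e^{[\mu]}$. Its kernel is spanned by the $e_i^p$, and its cokernel by the $e_i^{[p]}$.

\begin{proof}[Proof of Proposition \ref{P:Cokernel}]
\emph{Step 1: reduction to $G$.} Shrink $Y$ so that $\Xi$ is closed. By (E4), the module in question is $H^{s+7}_\Lambda$ with coefficients in $M\otimes\cH$, where $\cH=\cH^{32}_{\Xi\times\bA^s}(\cO)$. The sheaf $M\otimes\cH$ has an exhaustive filtration whose $j$-th layer is $M\otimes\det N\otimes D^jN$, for $j\geq0$. The layers are sheaves on $\Xi\times\bA^s$, and all the associated long exact sequences are $K[t]$-linear.

By Lemma \ref{L:Immersion}, we have $\Xi=\Pi\times^{T\times G}\Omega$. Using $T$, we may further restrict to the slice of $\Omega$ where all $b_{\gamma_v}=1$. The group that remains is the product of $G$ with the scalars in $\Pi$, and the scalars act trivially on the slice and on every layer. By (E1), we can compute the cohomology of the layers $G$-equivariantly on the slice. There $\det N\cong(\det V)^{-16}\otimes\cO$ by \eqref{E:Gamma}, so the $j$-th layer becomes $D^pV\otimes D^jN$.

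The product of the slice with $\bA^s$ is $Z\times C$. Here $C$ is the space of the entries $c_\eta$, a direct sum of copies of $V$, and
\[
Z=\End(V)^{32}\times\bA^2\times\bA^2\times(\bA^2\setminus0)^3\times\bA^s
\]
has coordinates $a$, $x$, $u$, $w$ and $t'=t-\varphi$. The group $G$ acts only on the first factor of $Z$. The support is $Z'\times C$, where $Z'=\{u=0,\ t'=0\}$. The bundle $N$ is pulled back from $Z$, where it is the cokernel of the map $\Gamma\colon\cA\to\cB$ in \eqref{E:Gamma}. For a $G$-equivariant sheaf $\mathcal E$ on $Z$, put
\[
h^i(\mathcal E)=H^{i+s+5}_{Z'}\bigl(Z/G,\ D^pV\otimes\mathcal E\bigr).
\]
The cohomology of the $j$-th layer in degree $i+s+5$ is then $h^i(K[C]\otimes D^jN)$. The degree of interest is $i=2$.

\emph{Step 2: trivial bundles.} A punctured plane has cohomology in degrees $0$ and $1$ only. By the K\"unneth formula, $R\Gamma_{Z'}(Z,\cO)$ is therefore the tensor product of $A$ with a complex of trivial $G$-modules. That complex has no cohomology above degree $2+3+s$, and its cohomology in that degree is $\sE$. Since $A$ is good, Proposition \ref{P:Theta} gives
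\begin{gather}
h^i(P\otimes\cO)=0\quad\text{for $i\geq2$ and $P$ good},\label{E:Van1}\\
h^i(V^{*(1)}\otimes\cO)=0\quad\text{for }i\geq3,\qquad h^2(V^{*(1)}\otimes\cO)=\Theta\otimes\sE.\label{E:Van2}
\end{gather}

\emph{Step 3: the layers with $j\neq p$.} For every $j$, the Koszul complex
\[
\cdots\longrightarrow{\textstyle\bigwedge^2}\cA\otimes S^{j-2}\cB\longrightarrow\cA\otimes S^{j-1}\cB\longrightarrow S^j\cB
\]
is a finite left resolution of $S^jN$. Its terms are trivial bundles. Their fibers are direct sums of tensor products of symmetric and exterior powers of $V^*$, and hence are good. By \eqref{E:Van1} and dimension shifting,
\begin{equation}\label{E:Van3}
h^i(P\otimes S^jN)=0\quad\text{for $i\geq2$, all $j$, and $P$ good}.
\end{equation}
The module $K[C]$ is good, and $D^jN\cong S^jN$ for $j<p$. So the layers with $j<p$ have $h^2=h^3=0$.

The center of $G$ acts trivially on $Z$, and it acts on $D^pV\otimes K[C]_l\otimes D^jN$ with weight $p-l-j$. Only weight zero contributes to cohomology. Thus the layers with $j>p$ have no cohomology at all, and for $j=p$ only the constants in $K[C]$ contribute. The long exact sequences of the filtration now identify the module in the proposition with $h^2(D^pN)$.

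\emph{Step 4: the layer $j=p$.} Apply \eqref{E:Van2} to the exact sequence
\[
0\longrightarrow F^*\cA\longrightarrow F^*\cB\longrightarrow F^*N\longrightarrow0 .
\]
It shows that $h^i(F^*N)=0$ for $i\geq3$, and that $h^2(F^*N)$ is the cokernel of $h^2(F^*\Gamma)$. The matrix of $F^*\Gamma$ is obtained by raising the entries of $\Gamma$ to the $p$-th power, so $h^2(F^*\Gamma)$ is the map \eqref{E:GammaP}.

Finally, let $\mathcal I$ be the image of the middle map in \eqref{E:FourTerm}. For $i\geq2$, both outer terms of the exact sequence
\[
h^i(S^pN)\longrightarrow h^i(\mathcal I)\longrightarrow h^{i+1}(F^*N)
\]
vanish, the first by \eqref{E:Van3}. Hence $h^2(\mathcal I)=h^3(\mathcal I)=0$, and $h^2(D^pN)\cong h^2(F^*N)$.
\end{proof}

\section{Tridiagonal matrices and associated primes}\label{S:Tridiagonal}

It remains to prove Proposition \ref{P:Primes}. We extract a sequence of finitely generated $B$-modules from the cokernel of \eqref{E:GammaP}, and we distinguish their supports at tuples of scalar matrices.

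\subsection{Graded pieces of the cokernel}

Write $\bar x_l=x_l^p$ and $\bar u_l=u_l^p$. Let $\sS_k\subset K[x]$ be the space of forms of degree $k$ in $\bar x_1,\bar x_2$. Let $\sD_k\subset\delta(u)$ be the span of the monomials $u_1^{-1-pj}u_2^{-1-p(k-j)}$ with $0\leq j\leq k$. Both spaces have dimension $k+1$. The sum of the $\sS_k$ is a direct summand of $K[x]$ over $K[\bar x]$. Likewise the sum of the $\sD_k$ is a direct summand of $\delta(u)$ over $K[\bar u]$, and $\bar u_l\sD_{k+1}\subset\sD_k$.

For $k\geq0$, the first two groups of components of \eqref{E:GammaP} define a $B$-linear map
\begin{equation}\label{E:GammaK}
\Theta\otimes\Bigl((\sS_k\otimes\sD_{k+1})^2\oplus(\sS_{k+1}\otimes\sD_{k+1})^4\oplus(\sS_{k+1}\otimes\sD_{k+2})^2\Bigr)
\longrightarrow\Theta\otimes(\sS_{k+1}\otimes\sD_{k+1})^8,
\end{equation}
where the three summands hold $f_1$, $f_2$ and $f_3$. Let $C_k$ be its cokernel. This is a finitely generated $B$-module, and we make it a $K[t]$-module by $t\mapsto\varphi$.

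\begin{lemma}\label{L:Embed}
Each $C_k$ is isomorphic to a $K[t]$-submodule of the cokernel of \eqref{E:GammaP}.
\end{lemma}

\begin{proof}
The map \eqref{E:GammaP} does not involve $t'$, so its cokernel has the form $C'\otimes\delta(t')$. The socle of $\delta(t')$ gives a copy of $C'$ on which $t$ acts as $\varphi$. After shifting the degrees of the components, the presentation of $C'$ is homogeneous for the three total degrees in $x$, $u$ and $w$. Take the graded piece in which the source involves only the socle of $\delta(w)$. In this piece, the targets of the components $-w_{vl}^pf_v$ are zero spaces. Passing to the direct summands $\bigoplus\sS_k$ and $\bigoplus\sD_k$, and fixing the degrees in $x$ and $u$, leaves exactly \eqref{E:GammaK}. So $C_k$ is a direct summand of $C'$.
\end{proof}

For $\lambda\in K^{32}$, let $\fm_\lambda\subset B$ be the maximal ideal of the tuple of scalar matrices $a_i=\lambda_i$. Let $\Gamma_k(\lambda)$ be the linear map obtained from \eqref{E:GammaK} on replacing $\Theta$ by $K$ and $\theta(a_i)$ by $\lambda_i^p$. Its matrix is square, because
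\[
2(k+1)(k+2)+4(k+2)^2+2(k+2)(k+3)=8(k+2)^2 .
\]

\begin{lemma}\label{L:Support}
We have $\fm_\lambda\in\Supp C_k$ if and only if $\det\Gamma_k(\lambda)=0$.
\end{lemma}

\begin{proof}
Grade $A$ by giving degree one to the entries of the matrices $a_i-\lambda_i$. This grading is $G$-stable, so it induces gradings on $B$ and $\Theta$. The ideal $\fm_\lambda$ is the part of $B$ of positive degree. By Proposition \ref{P:Theta}, the graded space $\Theta/\fm_\lambda\Theta$ is finite-dimensional, and its part of degree zero is $K$. Since the $p$-th power map is additive, $\theta(a_i)-\lambda_i^p$ raises the degree by $p$.

Modulo $\fm_\lambda$, the map \eqref{E:GammaK} is therefore block triangular, with at least one diagonal block, and every diagonal block equals $\Gamma_k(\lambda)$. Its cokernel $C_k/\fm_\lambda C_k$ vanishes exactly when $\Gamma_k(\lambda)$ is invertible. Nakayama's lemma completes the proof.
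\end{proof}

\subsection{A one-parameter family}

Write $f_1=(e,e')$, $f_2=(g_1,g_2,g_3,g_4)$ and $f_3=(r,r')$. As $K$ is perfect, we may prescribe the scalars $\lambda_i^p$ freely. For $\tau\in K$, choose $\lambda(\tau)$ so that the kernel of $\Gamma_k(\lambda(\tau))$ is defined, for every $k$, by the equations
\begin{equation}\label{E:System}
\begin{aligned}
\bar x_1(e,e')&=(g_1,\ g_2),&\qquad\bar u_1(r,r')&=(-g_3-\tau g_2,\ -g_4),\\
\bar x_2(e,e')&=(g_3,\ g_4),&\qquad\bar u_2(r,r')&=(g_1,\ g_2+\tau g_3).
\end{aligned}
\end{equation}

\begin{lemma}\label{L:Roots}
The determinant of $\Gamma_k(\lambda(\tau))$ is a nonzero polynomial in $\tau$. It vanishes at $\tau=-\zeta-\zeta^{-1}$ whenever $\zeta^{2k+3}=1$ and $\zeta\neq1$.
\end{lemma}

\begin{proof}
The equations on the left of \eqref{E:System} determine $f_2$ from $f_1$. The dual Koszul complex
\[
0\longrightarrow\sD_{k+2}\xrightarrow{(\bar u_1,\ \bar u_2)}\sD_{k+1}^2\xrightarrow{(-\bar u_2,\ \bar u_1)}\sD_k\longrightarrow0
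\]
is exact, which allows us to eliminate $f_3$. The kernel of $\Gamma_k(\lambda(\tau))$ is thus identified with the space of pairs $e,e'\in\sS_k\otimes\sD_{k+1}$ satisfying
\begin{equation}\label{E:Reduced}
\sigma e+\tau\,\bar x_1\bar u_2\,e'=0,\qquad\tau\,\bar x_2\bar u_1\,e+\sigma e'=0,\qquad\text{where }\sigma=\bar x_1\bar u_1+\bar x_2\bar u_2 .
\end{equation}
These are equations in $\sS_{k+1}\otimes\sD_k$.

In both the source and the target, write $[i,j]$ for the basis monomial containing $\bar x_1^i$ and $u_1^{-1-pj}$. In the source, $0\leq i\leq k$ and $0\leq j\leq k+1$. In the target, we set $[i,j]=0$ unless $0\leq j\leq k$. Then
\[
\sigma[i,j]=[i+1,j-1]+[i,j],\qquad\bar x_1\bar u_2[i,j]=[i+1,j],\qquad\bar x_2\bar u_1[i,j]=[i,j-1].
\]
The map $\sigma$ preserves $i+j$. If $i+j\leq k$, then the term $[i,j]$ of $\sigma[i,j]$ is always nonzero. If $i+j>k$, then the term $[i+1,j-1]$ is always nonzero. Considering the least $i$ in the first case and the greatest in the second, we see that $\sigma$ is injective. Hence the determinant is nonzero at $\tau=0$.

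Now let $\tau=-\zeta-\zeta^{-1}$, and put $\omega_l=\zeta^l-\zeta^{-l}$. Then
\[
\omega_0=\omega_{2k+3}=0,\qquad\omega_{l-1}+\tau\omega_l+\omega_{l+1}=0,
\]
and $\omega_1\neq0$ because $\zeta$ has odd order greater than one. Set
\[
e=\sum_{i=0}^k\omega_{2i+1}[i,k+1-i],\qquad e'=\sum_{i=0}^k\omega_{2i+2}[i,k-i].
\]
The two left-hand sides in \eqref{E:Reduced} become
\[
\sum_{i=0}^k(\omega_{2i+1}+\tau\omega_{2i+2}+\omega_{2i+3})[i+1,k-i]
\qquad\text{and}\qquad
\sum_{i=0}^k(\omega_{2i}+\tau\omega_{2i+1}+\omega_{2i+2})[i,k-i].
\]
Both vanish, so the kernel is nonzero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Primes}]
Consider the sets
\[
\mathcal T_k=\{\tau\in K:\fm_{\lambda(\tau)}\in\Supp C_k\}.
\]
By Lemmas \ref{L:Support} and \ref{L:Roots}, each $\mathcal T_k$ is finite. Their union is infinite, since $K$ contains infinitely many roots of unity of odd order. So infinitely many of the closed sets $\Supp C_k$ are distinct. The support of $C_k$ is determined by its associated primes, and therefore $\bigcup_k\Ass_BC_k$ is infinite.

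Since $B$ is finite over $K[t]$, these primes have infinitely many distinct contractions to $K[t]$. By Lemmas \ref{L:Ass}(a) and \ref{L:Embed}, every such contraction is an associated prime of the cokernel of \eqref{E:GammaP}.
\end{proof}

\end{document}
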